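\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,booktabs}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\bg}{\bar\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\TTB}{\textsf{TTB}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Two-Timescale Protocol for Random Access without Carrier Sensing: Throughput Optimality and Application to Decentralized Learning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study random access when acknowledgments are the only feedback. Queues share a slotted medium, transmissions on adjacent links of a conflict graph destroy each other, and a node learns only whether its own transmissions succeed. Polynomial backoff is known to achieve the capacity region of a complete graph, whereas the protocols known to achieve it on general graphs use carrier sensing or messages. We give a two-timescale backoff (\TTB) protocol that achieves the capacity region of every finite conflict graph from acknowledgments alone. All nodes run the same rule, with no identities, no shared randomness, and no knowledge of the graph or the load. A node may have several links with unknown success probabilities. At load $1-\eps$, the mean queue length is $\eps^{-\mathcal O((\log\log(1/\eps))^4)}$ on every fixed network. It is polynomial in $1/\eps$ if one parameter is chosen small enough for the network. As an application, anonymous queues that compete for servers of unknown quality can stabilize themselves at every load below the centralized capacity.
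\end{abstract}

\section{Introduction}
Consider $n$ queues that share a slotted medium and evolve as
\begin{equation}\label{eq:queue}
Q_i(t+1)=Q_i(t)-Y_i(t)+A_i(t),\qquad i=1,\dots,n,
\end{equation}
where $A_i(t)$ indicates an arrival and $Y_i(t)$ a successful transmission. Node $i$ owns a finite nonempty set $\cA_i$ of \emph{links}, which may stand for channels or servers. The links are the vertices of an undirected \emph{conflict graph} $G$ in which every $\cA_i$ is a clique. In each slot, a node with a nonempty queue may send one packet on one of its links. A packet sent on link $m$ is delivered if no adjacent link is used in that slot and a coin $\xi_m(t)$ of mean $p_m\in(0,1]$ equals one. The classical collision model has one link per node and $p\equiv1$.

Let $\cI$ be the family of independent sets of $G$. The links that escape collision in a slot form a member of $\cI$. Hence no scheduler can sustain arrival rates outside the \emph{capacity region}
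\begin{equation}\label{eq:cap}
\Lambda:=\operatorname{conv}\{u(S):S\in\cI\},\qquad u_i(S):=\textstyle\sum_{m\in S\cap\cA_i}p_m .
\end{equation}
A protocol is \emph{throughput optimal} if it makes the system positive recurrent for every rate vector in the interior of $\Lambda$. The centralized max-weight rule has this property \cite{TE}.

Reaching all of $\Lambda$ without a controller is difficult, because a node has to find out when its neighbors are using the medium. Carrier sensing reveals this at no cost. Without it, the only test is to transmit, and each test may destroy a neighbor's packet. A fixed rate of tests wastes a fixed share of the capacity, and a lightly loaded node cannot see that it is disturbing a congested one.

H{\aa}stad, Leighton and Rogoff \cite{HLR} overcame this obstacle on the complete graph. Shah, Shin and Tetali \cite{SST} treated all graphs, but their nodes sense their neighbors' attempts after every slot. To our knowledge, the question between these two results has remained open: \emph{is there a protocol that is throughput optimal on every conflict graph when each node sees only its own queue and its own acknowledgments?}

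\begin{table}[t]
\centering\small
\caption{Stability guarantees for random access. The load is $1-\eps$. Implied constants depend on the network and on a lower bound for the arrival rates.}\label{tab}
\medskip
\begin{tabular}{llll}
\toprule
 & Conflict graph & Feedback & Guarantee\\
\midrule
\cite{HLR} & complete & acknowledgments & all of $\Lambda$\\
\cite{GM} & client--server & acknowledgments & part of $\Lambda$\\
\cite{RSS,SS,GS} & any & sensing, longest queue & all of $\Lambda$\\
\cite{SST} & any & sensing after each slot & all of $\Lambda$\\
\midrule
Theorem~\ref{th:univ} & any & acknowledgments & all of $\Lambda$, mean $\eps^{-\mathcal O((\log\log(1/\eps))^4)}$\\
Theorem~\ref{th:poly}$^\dagger$ & any & acknowledgments & all of $\Lambda$, mean $\eps^{-\mathcal O(1)}$\\
\bottomrule
\end{tabular}

\smallskip
$^\dagger$One parameter must lie below a threshold that depends on $G$ and $p$.
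\end{table}

We answer this question affirmatively. Our argument resembles the analysis of two-timescale stochastic approximation by Hong, Wai, Wang and Yang \cite{HWWY}. There, a fast variable tracks the solution of an inner problem without ever solving it, and convergence follows from coupled inequalities for the tracking error and the outer descent. Here the schedule is the fast variable and the queue vector is the slow one. The paper makes three contributions.
\begin{itemize}
\item We introduce the \TTB\ protocol. It combines a slowly decaying backoff probability with holding times that grow with the local queue.
\item We prove that \TTB\ is throughput optimal and bound its mean queue length; see Table~\ref{tab}. Short queues and backoff counters are not slow variables, so our bound on the tracking error does not tend to zero. We construct a Lyapunov function for which an error of this size costs no capacity.
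\item We apply the result to decentralized learning in multi-server queues with collisions.
\end{itemize}
Section~\ref{sec:alg} presents the protocol, \S\ref{sec:main} the main results and their analysis, and \S\ref{sec:app} the application. The appendices contain all omitted proofs.

\subsection{Related Works}
With acknowledgments only, superlinear polynomial backoff is stable on a single channel whenever the total arrival rate is below one \cite{HLR}. Goldberg and MacKenzie \cite{GM} extended this to several servers. They require that, for every client--server pair, the rates involving either member sum to less than one, which is in general stronger than the capacity constraint. On general graphs, Stolyar \cite{Sto} adapts Aloha probabilities to neighboring queue lengths. This stabilizes the region that independent access probabilities can serve, which is in general smaller than $\Lambda$.

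A second line of work reaches all of $\Lambda$ through carrier sensing. It began with Jiang and Walrand \cite{JW} and Rajagopalan, Shah and Shin \cite{RSS}, and was developed in \cite{SS,GS,NTS,SST}. From these papers we take the idea of approximating the max-weight schedule by a Gibbs distribution whose weights grow slowly with the queues. Weights that grow too fast can cause instability \cite{GBW}. Kim, Ni, Srikant and Vaidya \cite{KNSV} use probes and acknowledgments to cope with imperfect sensing. They obtain a fraction of the capacity that approaches one as a fixed access probability is made small. Our protocol also probes, but its overhead adapts to the load. Payoff-based learning rules \cite{MYP,RR} use similarly little information. They optimize a utility up to an error set by a common noise parameter, and do not address queue stability.

Two-timescale stochastic approximation is due to Borkar \cite{Bor}, and our proof resembles in outline the coupled-inequality scheme of \cite[\S3.3]{HWWY}. It has three antecedents. The inner bound is a version, for adapted transition probabilities, of the fact that bounded multiplicative changes to a finite Markov chain change its stationary law by bounded factors \cite{FW}; such comparisons are also used in \cite{SST}. The outer bound rounds a weight vector while keeping the signs of finitely many linear forms, in the spirit of Frank and Tardos \cite{FT}. The last step uses drift over state-dependent windows \cite{MT}.

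\paragraph{Notations} We write $d$ for the number of links, $M=|\cI|$, $p_*=\min_mp_m$, and $i(m)$ for the owner of link $m$. The $e_i$ are the coordinate vectors, and $N(z):=1+\|z\|_1$. Logarithms are natural. The letter $C$ denotes constants that depend only on the network $(G,p)$ and on $a_0$ and $\gamma(\cdot)$ below. The same holds for the thresholds implied by ``large'' and for $o(1)$ terms. None of them depends on $\eps$.

\section{Two-Timescale Backoff Protocol for \eqref{eq:queue}}\label{sec:alg}
We make one assumption on the traffic and one on the single parameter of the protocol.

\begin{assumption}\label{ass:a}
The $A_i(t)$ and $\xi_m(t)$ are independent Bernoulli variables with means $a_i$ and $p_m$. Moreover, $a\in(1-\eps)\Lambda$ and $\min_ia_i\ge a_0$, for some $\eps\in(0,1/16]$ and $a_0>0$.
\end{assumption}

Every interior point of $\Lambda$ satisfies this condition for some $\eps$ and $a_0$.

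\begin{assumption}\label{ass:g}
The function $\gamma:[0,\infty)\to(0,1/2]$ is nonincreasing, and $\gamma(x)^2\log(1+x)$ is nondecreasing. As $x\to\infty$, we have $\gamma(x^2)/\gamma(x)\to1$ and $\gamma(x)^4\log x\to\infty$.
\end{assumption}

Every constant in $(0,1/2]$ qualifies, and so does
\begin{equation}\label{eq:univ}
\gamma(x)=\frac1{2+\log\log(x+e)} .
\end{equation}
For \eqref{eq:univ}, the logarithmic derivative of $\gamma(x)^2\log(1+x)$ is $\frac1{(1+x)\log(1+x)}-\frac{2\gamma(x)}{(x+e)\log(x+e)}\ge0$, and the other conditions are immediate. Define the probing probability, the release probability and the block length by
\begin{equation}\label{eq:par}
g(x):=\tfrac12(1+x)^{-\gamma(x)^2},\qquad r(x,\hat p):=g(x)(1+x)^{-\gamma(x)\hat p},\qquad \ell(x):=\lceil1/g(x)\rceil .
\end{equation}
Under Assumption~\ref{ass:g}, $g$ decreases to zero and $\gamma(x)\log(1+x)$ is nondecreasing.

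\begin{center}
\fbox{\begin{minipage}{0.95\textwidth}
\begin{center}\textbf{Algorithm 1. Two-Timescale Backoff (\TTB) at node $i$}\end{center}
\textbf{S0)} Keep a backoff counter $b_m$ and an estimate $\hat p_m$ for each $m\in\cA_i$, and two block counters $c,y$. The node is either \emph{waiting} or \emph{holding} one link. Initially it is waiting and all variables are zero. In slot $t$, do S1 or S2, and then S3.

\smallskip
\textbf{S1)} \emph{Waiting.} If $Q_i(t)\ge1$, choose $m\in\cA_i$ uniformly and send a packet on it with probability $g(b_m)$. We call this a \emph{probe}. If the probe fails, add one to $b_m$. If it succeeds, set $b_m=c=y=0$ and hold $m$ from the next slot on.

\smallskip
\textbf{S2)} \emph{Holding $m$.} Send a packet on $m$. With probability $r(Q_i(t),\hat p_m)$, whatever the outcome, release $m$ and be waiting in the next slot. Then add one to $c$ and $Y_i(t)$ to $y$. If $c\ge\ell(Q_i(t))$, the block is complete: set $\hat p_m=y/c$ and then $c=y=0$.

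\smallskip
\textbf{S3)} If $Q_i(t+1)=0$, become waiting and set $c$, $y$ and all estimates to zero. Keep the $b_m$.
\end{minipage}}
\end{center}

All random choices are private and independent. A holder does not back off after a collision, which gives the protocol its basic structure.

\begin{Lemma}\label{lem:basic}
The held links always form an independent set. Let $J\ge1$ be an integer. In any run of consecutive slots during which $m$ is held, $m$ collides at most $dJ$ times with probes whose counter is below $J$. In any slot, the conditional probability that some link with counter at least $J$ is probed is at most $dg(J)$.
\end{Lemma}
\begin{proof}
By S3 a holder has a packet, so it transmits in every slot. A probe on an adjacent link therefore fails, as do simultaneous probes on adjacent links. This preserves independence. While $m$ is held, every use of an adjacent link is a failed probe. It raises that link's counter, and nothing lowers the counter. This proves the second claim. The third holds because $g$ is nonincreasing.
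\end{proof}

The design has a bilevel interpretation. With $w_i=\gamma(Q_i)\log(1+Q_i)$, node $i$ holds link $m$ for about $e^{w_ip_m}$ slots, up to the smaller factor $1/g$. The set of held links should thus resemble a sample from the solution of the inner problem
\begin{equation}\label{eq:inner}
\max_{\pi}\ \sum_{S}\pi(S)\ip{w}{u(S)}-\sum_S\pi(S)\log\pi(S),
\end{equation}
which is $\pi(S)\propto e^{\ip{w}{u(S)}}$. The recursion \eqref{eq:queue} is the outer update. A small $\gamma$ makes the schedule move much faster than the long queues, and so plays the role of the small step size ratio in \cite{HWWY}.

\subsection{Applications}
\paragraph{Hidden terminals} Two transmitters may collide at a receiver although they cannot hear each other. Carrier sensing does not detect such a conflict. In our model it is an ordinary edge of $G$.

\paragraph{Channel selection} A radio that can use one of several channels has one link per channel. The channels may differ in reliability and in the sets of radios that they put in conflict. The case of servers shared by all nodes is treated in \S\ref{sec:app}.

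\section{Main Results}\label{sec:main}
We first define the two notions on which the results and their proofs rest.

\paragraph{Stability} The queues and the local variables form a Markov chain $X(t)$ on a countable set. We allow every state in which the held links are independent, the estimates are rationals in $[0,1]$, $0\le y\le c$, and nodes with empty queues are as S3 leaves them. Let $o$ be the state in which all queues and variables are zero. The system is \emph{stable} if, from every state, the first positive time at which $X=o$ has finite mean. The chain is then positive recurrent on the states reachable from $o$. We write $Q(\infty)$ for the stationary queue vector.

\paragraph{Tracking Error} Fix a state at time $0$ with queue vector $q$, and put
\[
N:=N(q),\qquad \nu:=\log N,\qquad \bg:=\gamma(N),\qquad T:=\lceil N^\kappa\rceil,
\]
where $\kappa$ is a small constant fixed in \eqref{eq:const}. Call node $i$ \emph{long} if $q_i\ge4T$ and \emph{short} otherwise. Let $\cI'\subseteq\cI$ consist of the sets that contain only links of long nodes. Let $S(t)\in\cI'$ be the set of links held by long nodes in slot $t$. With $W_m:=\bg p_m\log(1+q_{i(m)})$ and $W(S):=\sum_{m\in S}W_m$, define on $\cI'$
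\begin{equation}\label{eq:track}
\pi(S):=\frac{e^{W(S)}}{Z},\qquad \mu(S):=\frac1T\sum_{t=0}^{T-1}\PP(S(t)=S),\qquad \Delta:=\max_{S\in\cI'}\log\frac{\mu(S)}{\pi(S)},
\end{equation}
where $Z$ normalizes $\pi$. The \emph{tracking error} $\Delta$ compares the schedules actually used with the solution of \eqref{eq:inner} for the long nodes, at frozen weights.

\subsection{One Protocol for All Networks}
\begin{Theorem}\label{th:univ}
Let every node run \TTB\ with the function \eqref{eq:univ}. For every network $(G,p)$, under Assumption~\ref{ass:a}, the system is stable and
\[
\EE\|Q(\infty)\|_1\le\eps^{-C(\log\log(1/\eps))^4}.
\]
In particular, \TTB\ is throughput optimal on every conflict graph.
\end{Theorem}

In the classical collision model, this extends the stability region of \cite{HLR} from complete graphs to all graphs. It also attains the region of \cite{SST} without any sensing. The protocol has no parameter to tune, and the nodes need no common time origin.

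\subsection{Polynomial Queue Lengths}
\begin{Theorem}\label{th:poly}
For every network $(G,p)$ there are $\kappa,\gamma_0>0$ with the following property. If every node runs \TTB\ with a constant $\gamma\in(0,\gamma_0]$, then under Assumption~\ref{ass:a} the system is stable and
\[
\EE\|Q(\infty)\|_1\le C\eps^{-7/(\kappa\gamma^4)} .
\]
\end{Theorem}

The threshold $\gamma_0$ does not depend on the load, so one choice of $\gamma$ covers the whole interior of $\Lambda$. For $p\equiv1$, a bound on the number of links suffices to choose $\gamma$, since only finitely many networks obey such a bound.

\subsection{Stability Analysis}\label{sec:ana}
Both theorems come from one argument. Our bound on $\Delta$ will be a small but fixed fraction of the largest weight. In the usual max-weight analysis, such an error loses a fixed fraction of the capacity. The following Lyapunov function avoids the loss. Its approximate gradient $\omega$ turns every nearly optimal schedule into an exactly optimal one.

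\begin{Lemma}\label{lem:lyap}
There are $\delta\in(0,1]$, a function $L:\RR_+^n\to\RR$ and a map $\omega:\RR_+^n\setminus\{0\}\to[0,1]^n$ with $\max_i\omega_i=1$, all depending only on $(G,p)$, such that the following hold.
\begin{enumerate}
\item[(a)] $|L(z)|\le n\|z\|_1$ and $0\le\|z\|_1-L(z)\le nN(z)^{1-\delta}$.
\item[(b)] Let $v=-e_i$, or $v=u(S)-u(S')$ with $S,S'\in\cI$. Then
\[
\textstyle\sum_jv_j\log(1+z_j)\ge-\delta\log N(z)+n\log n\quad\Longrightarrow\quad\ip{v}{\omega(z)}\ge0 .
\]
\item[(c)] Let $z_s=z+s(z'-z)$, and suppose that $N(z_s)\ge N_-\ge3$ for all $s\in[0,1]$. Then
\[
\Big|L(z')-L(z)-\int_0^1\ip{\omega(z_s)}{z'-z}\,ds\Big|\le C\|z'-z\|_1N_-^{-\delta}.
\]
\end{enumerate}
\end{Lemma}
The construction is in Appendix~\ref{app:lyap}. We now fix
\begin{equation}\label{eq:const}
\kappa:=\frac{\delta}{48nM},\qquad\gamma_0:=\frac{\kappa}{2n+4},\qquad\eta:=3\kappa\bg\nu .
\end{equation}
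From here on, Assumptions~\ref{ass:a} and~\ref{ass:g} are in force, and $\gamma(x)\le\gamma_0$ for all large $x$. This covers both theorems. Let $B:=\max_mb_m$ at time $0$.

The lack of sensing creates two error terms. Let $E_{\rm col}$ be the expected number of pairs $(m,t)$ with $t<T$ such that $m\in S(t)$ and $m$ suffers a collision in slot $t$. Call a slot $t\in\{0,\dots,T\}$ \emph{flawed} if some $m\in S(t)$ has $|\hat p_m-p_m|>\kappa$ at its start. Let $E_{\rm est}$ be the expected number of flawed slots.

\begin{Lemma}\label{lem:err}
If $N$ is large and $B\le N^3$, then $E_{\rm col}\le CTN^{-\kappa\bg^4/2}$ and $E_{\rm est}\le CN^{4\bg^2}$.
\end{Lemma}
See \S\ref{app:err}. The core of the proof is the next pair of coupled inequalities. The first bounds the tracking error in terms of $\eta$, which covers the effect of everything that moves during the window. The second bounds the outer drift in terms of the tracking error.

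\begin{Lemma}\label{lem:coupled}
If $N$ is large and $B\le N^3$, then
\begin{align}
\Delta&\le4nM\eta+\log\big(1+M(2+4E_{\rm est})Z/T\big),\label{eq:in}\\
\EE L(Q(T))-L(q)&\le-\eps p_*T+nMTe^{\Delta}N^{-\delta\bg/2}+E_{\rm col}+n\sqrt T+CTN^{-\delta}.\label{eq:out}
\end{align}
\end{Lemma}
See \S\ref{app:in} and \S\ref{app:out}. The remaining states are those with a very large backoff counter. For these we use
\[
V(X):=L(Q)^2+\max_mb_m .
\]

\begin{Lemma}\label{lem:counter}
If $B$ is large and $B>N^3$, then $T':=2\lceil B^{1/4}\rceil$ satisfies
\[
\textstyle\EE\big[V(X(T'))+\sum_{t<T'}N(Q(t))\big]\le V(X(0)).
\]
\end{Lemma}
See \S\ref{app:counter}.

\paragraph{Proof of Theorems~\ref{th:univ} and~\ref{th:poly}}
Suppose first that $N$ is large and $B\le N^3$. We have $Z\le MN^{n\bg}$ and $n\bg+4\bg^2\le(n+2)\bg\le\kappa/2$. By Lemma~\ref{lem:err}, $M(2+4E_{\rm est})Z/T\le CN^{-\kappa/2}\le1$. This is where the two timescales separate. Hence \eqref{eq:in} and \eqref{eq:const} give $e^\Delta\le2N^{\delta\bg/4}$. Substituting in \eqref{eq:out}, we obtain
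\begin{equation}\label{eq:drift}
\EE L(Q(T))-L(q)\le T\big(-\eps p_*+CN^{-\kappa\bg^4/2}\big).
\end{equation}
Fix large constants $N_0$ and $C_1$. Let $N_\eps\ge N_0$ be the least integer such that
\begin{equation}\label{eq:Neps}
x^{\kappa\gamma(x)^4/2}\ge C_1/\eps\qquad\text{for all }x\ge N_\eps .
\end{equation}
It exists by Assumption~\ref{ass:g}. For $N\ge N_\eps$, the right side of \eqref{eq:drift} is at most $-\eps p_*T/2$.

Lemma~\ref{lem:lyap} gives $L(q)\ge N/2$ and $|L(Q(T))-L(q)|\le CT$. The largest counter grows by at most $T$. Expanding the square in $V$ therefore yields
\[
\EE V(X(T))-V(X(0))\le-\tfrac12\eps p_*TN+CT^2\le-\tfrac14\eps p_*TN .
\]
The last step uses $T/N\le2N^{-\kappa\bg^4/2}$ and \eqref{eq:Neps}. Since $N(Q(t))\le2N$ for $t\le T$, we conclude that
\begin{equation}\label{eq:foster}
\textstyle\EE\big[V(X(T))+\lambda\sum_{t<T}N(Q(t))\big]\le V(X(0)),\qquad\lambda:=\eps p_*/8 .
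\end{equation}

Let $\cK$ be the set of states with $N\le N_\eps$ and $B\le N_\eps^3$. A state outside $\cK$ has either $B\le N^3$ and $N>N_\eps$, or $B>N^3$ and $B>N_\eps^3$. In the second case, Lemma~\ref{lem:counter} gives \eqref{eq:foster} with $T'$ in place of $T$. So every state outside $\cK$ has a window for which \eqref{eq:foster} holds. Lemma~\ref{lem:foster} in Appendix~\ref{app:aux} then shows that the system is stable and
\[
\EE\|Q(\infty)\|_1\le CN_\eps^3/\eps .
\]
For constant $\gamma$, \eqref{eq:Neps} gives $N_\eps\le C\eps^{-2/(\kappa\gamma^4)}$, which proves Theorem~\ref{th:poly}. For \eqref{eq:univ}, it gives $\log N_\eps\le C\log(1/\eps)(\log\log(1/\eps))^4$, which proves Theorem~\ref{th:univ}.\qed

\section{Application to Decentralized Learning}\label{sec:app}
Consider $n$ queues and a finite set of servers. In each slot, every queue may send a packet to one server. If queue $i$ is the only one to choose server $j$, its packet is served with an unknown probability $p_{ij}\in(0,1]$. If several queues choose the same server, none is served. A queue cannot tell a collision from a service failure.

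\begin{Corollary}
Suppose that arrivals are independent Bernoulli with $0<a_i<\sum_jp_{ij}x_{ij}$ for all $i$, where $x$ is a nonnegative matrix with row and column sums at most one. If every queue runs \TTB\ with \eqref{eq:univ}, the system is stable and obeys the bound of Theorem~\ref{th:univ}.
\end{Corollary}
\begin{proof}
Take the pairs $(i,j)$ as links, adjacent when they share a queue or a server. The independent sets are the matchings. By the Birkhoff--von Neumann theorem, $\Lambda$ consists of the vectors $(\sum_jp_{ij}x_{ij})_i$ with $x$ as in the statement. Scaling down the rows of $x$ shows that Assumption~\ref{ass:a} holds.
\end{proof}

This is the region of a central scheduler that knows every $p_{ij}$. Learning in such systems was studied by Gaitonde and Tardos \cite{GT}, in a model where a server picks one of the competing packets. In models of that type, the centralized region is reached with shared randomness and coordination in \cite{SBP}, and with bids and knowledge of the slack in \cite{FLW}. The corollary needs none of these. On the other hand, the bounds of \cite{FLW} are polynomial in the size of the system, and we prove no such bound.

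\section{Conclusion}
Acknowledgments suffice for throughput optimality on every conflict graph, even when the links have unknown rates. The proof treats the schedule as a fast variable that tracks a regularized max-weight problem, and it tolerates a tracking error that does not vanish. The result has two limits. Our constants and exponents depend at least exponentially on the size of the network in general, and we do not claim that they are sharp. Conflicts must also be mutual, since Lemma~\ref{lem:basic} fails when one link can destroy another without being affected itself.

\appendix
\section{Omitted Proofs of Lemmas~\ref{lem:err}--\ref{lem:counter}}
In \S\ref{app:err}--\S\ref{app:out}, $N$ is large and $B\le N^3$. Queues and counters move by at most one per slot, except when a counter is reset. So up to time $T+1$, a long queue stays in $[q_i/2,2q_i]\subseteq[2T,2N]$, a short queue stays below $6T$, and all counters stay below $2N^3$. By Assumption~\ref{ass:g},
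\begin{equation}\label{eq:facts}
\gamma(x)=(1+o(1))\bg\ \text{ uniformly on }[T,2N],\qquad\log(1/g(x))\le4\bg^2\nu\ \text{ for }x\le2N^3 .
\end{equation}
The first fact follows by iterating $\gamma(x^2)/\gamma(x)\to1$. For the second, $\log(1/g(x))\le\log2+\bg^2\log(1+2N^3)$ and $\bg^2\nu\to\infty$. We also use $g(x)\le x^{-\bg^2}$ for $1\le x\le N$.

\subsection{Proof of Lemma~\ref{lem:err}}\label{app:err}
\paragraph{Collisions} A long holder releases with probability at most $g(T)\le N^{-\kappa\bg^2}$ per slot. Hence the expected number of holding periods of long nodes that meet the window is at most $n(1+TN^{-\kappa\bg^2})$. Lemma~\ref{lem:basic} with $J=\lceil N^{\kappa\bg^2/2}\rceil$ gives
\[
E_{\rm col}\le dJn(1+TN^{-\kappa\bg^2})+ndTJ^{-\bg^2}\le CTN^{-\kappa\bg^4/2}.
\]

\paragraph{Estimates} Choose a constant $J_0$ with $dg(J_0)\le\kappa/4$. Let $\chi(t)$ indicate that some link with counter at least $J_0$ is probed in slot $t$. Let $\mathcal E$ be the event that, for every link $m$ and every interval $I\subseteq\{0,\dots,T\}$ with $|I|\ge\ell(T)$,
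\[
\Big|\sum_{t\in I}(\xi_m(t)-p_m)\Big|\le\frac{\kappa|I|}4,\qquad\sum_{t\in I}\chi(t)\le\frac{\kappa|I|}2 .
\]
The conditional mean of $\chi(t)$ is at most $\kappa/4$. The Azuma--Hoeffding inequality and a union bound give $\PP(\mathcal E^c)\le(2d+1)(T+1)^2e^{-\kappa^2\ell(T)/8}$. Since $\bg^4\nu\to\infty$, we have $\ell(T)\ge e^{\kappa\bg^2\nu}\ge\nu^2$. Thus $(T+1)\PP(\mathcal E^c)\le1$, and $\mathcal E^c$ contributes at most one to $E_{\rm est}$.

Call a block of a long node \emph{fresh} if it starts at time $0$ or later. A completed fresh block occupies an interval $I$ with $|I|\ge\ell(T)\ge4dJ_0/\kappa$. On $\mathcal E$, Lemma~\ref{lem:basic} shows that it contains at most $dJ_0+\kappa|I|/2\le3\kappa|I|/4$ collisions. The estimate that it produces is therefore within $\kappa$ of $p_m$. Long queues do not empty, so S3 does not erase this estimate. On $\mathcal E$, a link can thus make a slot flawed only while it is held and has not yet completed a fresh block.

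We count these slots for a link of a long node $i$. Put $\ell_1=\ell(2q_i)$. A holding period that lasts $2\ell_1$ slots in the window completes a fresh block. As $\gamma$ is nonincreasing and at most $1/2$, we have $g(q_i/2)\le\sqrt2\,g(2q_i)$. The release probability is thus at most $\min\{1/2,3/\ell_1\}$ in each slot. So each holding period lasts $2\ell_1$ slots, or reaches the end of the window, with conditional probability at least $e^{-12}$. Each period contributes at most $2\ell_1$ slots to the count, and no period contributes after the first one of this kind. The expected count is at most $2e^{12}\ell_1$, which is at most $CN^{4\bg^2}$ by \eqref{eq:facts}. Summing over links finishes the proof.\qed

\subsection{Proof of the inner inequality \eqref{eq:in}}\label{app:in}
\paragraph{One slot} Conditionally on the past, the following hold in every slot $t\le T$.
\begin{enumerate}
\item[(i)] A long node that holds $m$ with $|\hat p_m-p_m|\le\kappa$ releases it with probability in $[e^{-W_m-\eta},e^{-W_m+\eta}]$.
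\item[(ii)] A short holder releases with probability at least $e^{-\eta}$.
\item[(iii)] For a waiting long node and any link $m$ that it owns, the probability that it probes $m$ and $\xi_m(t)=1$ is at least $e^{-\eta}$.
\item[(iv)] A long holder keeps its link, and a waiting node stays silent, with probability at least $1/2\ge e^{-\eta}$.
\end{enumerate}
To check these, note that $4\bg^2\nu\le\kappa\bg\nu$ and $\bg\nu\to\infty$. For (i), \eqref{eq:facts} gives $\gamma(Q_i)\log(1+Q_i)=\bg\log(1+q_i)+o(\bg\nu)$. Hence
\[
|\log(1/r)-W_m|\le4\bg^2\nu+\kappa\bg\nu+o(\bg\nu)\le\eta .
\]
For (ii), $\log(1/r)\le4\bg^2\nu+\gamma(6T)\log(1+6T)\le(2+o(1))\kappa\bg\nu$. In (iii), the probability is at least $p_*g(2N^3)/d$. Claim (iv) holds because $r\le g\le1/2$.

\paragraph{Two slots} Fix $t<T$. From the true state at time $t$, run a modified system for two slots with the same random inputs. In it, a long holder whose estimate is off by more than $\kappa$ uses $p_m$ in its release probability. Let $\tilde S$ be the set held by long nodes after these two slots. Then $\tilde S=S(t+2)$ unless slot $t$ or $t+1$ is flawed. With $K:=e^{2n\eta}$, we claim that on $\{S(t)=S\}$, for every $S'\in\cI'$,
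\begin{equation}\label{eq:two}
K^{-1}e^{-W(S\setminus S')}\le\PP(\tilde S=S'\mid X(0),\dots,X(t))\le Ke^{-W(S\setminus S')} .
\end{equation}

For the upper bound, every link of $S\setminus S'$ must be released in one of the two slots. There are at most $2^n$ ways to assign the slots. By (i), each has probability at most $e^{n\eta-W(S\setminus S')}$.

For the lower bound, prescribe the two slots as follows. In the first, nobody probes, the links of $S\cap S'$ are kept, and all other held links are released. In the second, the links of $S\cap S'$ are kept, the links of $S'\setminus S$ are probed and their coins equal one, and all other nodes are silent. The owners of $S'\setminus S$ are indeed waiting in the second slot, because $S'$ contains at most one link of each node. Their probes succeed because $S'$ is independent. By (i)--(iv), each node contributes a factor of at least $e^{-\eta}$ in each slot, with an extra factor $e^{-W_m}$ for each $m\in S\setminus S'$. This proves \eqref{eq:two}.

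\paragraph{Cuts} For $\cU,\cU'\subseteq\cI'$, let $\varphi(\cU,\cU')=\frac1T\sum_{t<T}\PP(S(t)\in\cU,\ S(t+2)\in\cU')$. The sum over $t<T$ of $\mathbf 1\{S(t)\in\cU\}-\mathbf 1\{S(t+2)\in\cU\}$ telescopes and is at most $2$. Hence
\begin{equation}\label{eq:cut}
\varphi(\cU,\cU^c)\le\varphi(\cU^c,\cU)+2/T .
\end{equation}
Put $f=\mu/\pi$, and list the sets of $\cI'$ so that their values satisfy $f_1\ge f_2\ge\cdots$. The last value is at most one. Let $\cU$ consist of the first $j<|\cI'|$ sets, and put
\[
H:=\frac1Z\sum_{S\in\cU,\,S'\notin\cU}e^{W(S\cap S')}\ge\frac1Z .
\]
We have $\mu(S)e^{-W(S\setminus S')}=f(S)e^{W(S\cap S')}/Z$, and $W(S\cap S')$ is symmetric in $S,S'$. So \eqref{eq:two} gives
\[
\varphi(\cU,\cU^c)\ge K^{-1}f_jH-2E_{\rm est}/T,\qquad\varphi(\cU^c,\cU)\le Kf_{j+1}H+2E_{\rm est}/T .
\]
With \eqref{eq:cut}, this yields $f_j\le K^2\big(f_{j+1}+(2+4E_{\rm est})Z/T\big)$. Iterating at most $M$ times gives $f_1\le K^{2M}\big(1+M(2+4E_{\rm est})Z/T\big)$, which is \eqref{eq:in}.\qed

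\subsection{Proof of the outer inequality \eqref{eq:out}}\label{app:out}
Call $S\in\cI'$ \emph{good} if $W(S)\ge\max_{\cI'}W-\delta\bg\nu/2$. Every other set has $\pi(S)\le N^{-\delta\bg/2}$. So the number $T_{\rm bad}$ of slots $t<T$ in which $S(t)$ is not good satisfies
\begin{equation}\label{eq:bad}
\EE T_{\rm bad}\le MTe^\Delta N^{-\delta\bg/2}.
\end{equation}

Let $z$ be any point on the segment from $q$ to $Q(T)$, and write $\omega=\omega(z)$. Then $N(z)\ge N/2$, so for large $N$,
\[
-\delta\nu/2-n\log2\ \ge\ -\delta\log N(z)+n\log n .
\]
For a short node, $\log(1+z_i)\le\log(1+6T)\le\delta\nu/2$. Lemma~\ref{lem:lyap}(b) with $v=-e_i$ gives $\omega_i=0$. Hence $h:=\max_{S\in\cI}\ip{\omega}{u(S)}$ is attained in $\cI'$. Also $p_*\le h\le n$, since $\max_i\omega_i=1$.

For a long node, $|\log(1+z_i)-\log(1+q_i)|\le\log2$. Let $S$ be good and $S'\in\cI'$, and put $v=u(S)-u(S')$. Since $W(S)=\bg\sum_iu_i(S)\log(1+q_i)$, we get
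\[
\textstyle\sum_iv_i\log(1+z_i)\ge-\delta\nu/2-n\log2 .
\]
Lemma~\ref{lem:lyap}(b) gives $\ip{\omega}{v}\ge0$. Thus $\ip{\omega}{u(S)}=h$ for every good $S$.

A long node is served whenever it holds a link whose coin equals one and which suffers no collision. Therefore
\[
Q_i(T)-q_i\le\sum_{t<T}\big(a_i-u_i(S(t))\big)+|\Xi_i|+\mathrm{Col}_i .
\]
Here $\mathrm{Col}_i$ counts the collisions of node $i$ as a holder, and
\[
\Xi_i=\sum_{t<T}\Big(A_i(t)-a_i-\sum_{m\in S(t)\cap\cA_i}(\xi_m(t)-p_m)\Big)
\]
is a sum of martingale differences with $\EE\Xi_i^2\le T$. Assumption~\ref{ass:a} gives $\ip{\omega}{a}\le(1-\eps)h$. Multiplying by $\omega_i$ and summing over the long nodes, we find
\[
\ip{\omega}{Q(T)-q}\le-\eps p_*T+nT_{\rm bad}+\sum_{i\text{ long}}\big(|\Xi_i|+\mathrm{Col}_i\big).
\]
This holds on every sample path, and the right side does not depend on $z$. Now apply Lemma~\ref{lem:lyap}(c) with $\|Q(T)-q\|_1\le nT$, take expectations, and use \eqref{eq:bad}.\qed

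\subsection{Proof of Lemma~\ref{lem:counter}}\label{app:counter}
Up to time $T'$, we have $N(Q(t))\le2B^{1/3}$ and all counters are at most $2B$. Since $\gamma(x)\log(1+x)$ is nondecreasing and $\gamma(2B)\le\gamma_0$, all values of $g$ and $r$ that occur are at least $\frac12(1+2B)^{-2\gamma_0}$.

Fix a link $m$ and consider two consecutive slots. In the first, let all holders release, nobody probe, and a packet arrive at $i(m)$. In the second, let $i(m)$ alone probe $m$ and succeed. This resets $b_m$. As $2(n+1)\gamma_0\le1/8$, its conditional probability is at least $B^{-1/8}/C$. The window contains at least $B^{1/4}$ disjoint pairs of slots, so $b_m$ is never reset with probability at most $\exp(-B^{1/8}/C)$. A counter that has been reset ends the window at a value of at most $T'$. Using Lemma~\ref{lem:lyap}(a),
\[
\EE\Big[V(X(T'))+\sum_{t<T'}N(Q(t))\Big]\le4n^2B^{2/3}+T'+2dBe^{-B^{1/8}/C}+2T'B^{1/3}.
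\]
For large $B$, this is at most $B\le V(X(0))$.\qed

\section{Omitted Proof of Lemma~\ref{lem:lyap}}\label{app:lyap}
\subsection{Rounding near-ties to ties}
Let $\Theta_k=\{\theta\in\RR^k:1=\theta_1\ge\dots\ge\theta_k\ge0\}$. We need a rounding in which each coordinate depends only on the larger ones and on itself. We obtain it by Fourier--Motzkin elimination.

\begin{Lemma}\label{lem:round}
For every finite $\mathcal D\subset\RR^k$ there are $\delta\in(0,1]$ and Lipschitz functions $\rho_j:\Theta_j\to\RR$, $j\le k$, with $\rho_1=1$, such that $\rho(\theta):=(\rho_j(\theta_1,\dots,\theta_j))_{j\le k}$ satisfies
\[
\ip{v}{\theta}\ge-\delta\quad\Longrightarrow\quad\ip{v}{\rho(\theta)}\ge0\qquad\text{for all }v\in\mathcal D,\ \theta\in\Theta_k .
\]
\end{Lemma}
\begin{proof}
For $k=1$, take $\delta$ smaller than every nonzero $|v|$. For $k>1$, write $v=(v',v_k)$ and $\theta=(\theta',\theta_k)$. Let $\mathcal C=\{0\}\cup\{-v'/v_k:v\in\mathcal D,\ v_k\ne0\}$. Apply the induction hypothesis to
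\[
\{c-\tilde c:c,\tilde c\in\mathcal C\}\cup\{v':v\in\mathcal D,\ v_k=0\},
\]
obtaining $\delta'$ and $\rho'=\rho'(\theta')$. Put $\tau=\delta'/3$, and choose $\Gamma>0$ with $\Gamma\tau\ge2\max_{c,\theta'}|\ip{c}{\rho'}|$. Define the Lipschitz function
\[
\rho_k(\theta):=\max_{c\in\mathcal C}\Big\{\ip{c}{\rho'}-\Gamma\max\{0,\ip{c}{\theta'}-\theta_k-\tau\}\Big\}.
\]
For every $c\in\mathcal C$, we claim that
\begin{equation}\label{eq:imp}
\theta_k\ge\ip{c}{\theta'}-\tau\ \Rightarrow\ \rho_k\ge\ip{c}{\rho'},\qquad\quad\theta_k\le\ip{c}{\theta'}+\tau\ \Rightarrow\ \rho_k\le\ip{c}{\rho'}.
\end{equation}
The first implication is immediate. For the second, consider the term of any $\tilde c$ in the maximum. If $\ip{\tilde c}{\theta'}\le\ip{c}{\theta'}+3\tau$, then $\ip{\tilde c}{\rho'}\le\ip{c}{\rho'}$ by induction. Otherwise $\ip{\tilde c}{\theta'}-\theta_k-\tau>\tau$, and the term is at most $\ip{\tilde c}{\rho'}-\Gamma\tau\le\ip{c}{\rho'}$.

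Choose $\delta\in(0,\delta']$ with $\delta\le\tau|v_k|$ whenever $v\in\mathcal D$ and $v_k\neq0$. If $v_k=0$, the conclusion holds by induction. Otherwise, $c=-v'/v_k$ satisfies $\ip{v}{\theta}=v_k(\theta_k-\ip{c}{\theta'})$ and $\ip{v}{\rho}=v_k(\rho_k-\ip{c}{\rho'})$. Use the first implication of \eqref{eq:imp} if $v_k>0$, and the second if $v_k<0$.
\end{proof}

\subsection{The Lyapunov function}
Apply Lemma~\ref{lem:round} with $k=n$ to the set $\mathcal D\subset[-1,1]^n$ of all vectors $u(S)-u(S')$, $\pm e_i$ and $e_i-e_j$, together with all their coordinate permutations. The vectors $e_i$ and $e_i-e_j$ give
\[
1=\rho_1\ge\dots\ge\rho_n\ge0,\qquad\rho_k=\rho_{k-1}\ \text{ whenever }\theta_k\ge\theta_{k-1}-\delta .
\]
For $k\ge2$ and $x\ge0$, define
\[
\psi_k(\theta_1,\dots,\theta_{k-1},x):=\rho_{k-1}(\theta_1,\dots,\theta_{k-1})-\rho_k(\theta_1,\dots,\theta_{k-1},\min\{x,\theta_{k-1}\}).
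\]
This function is Lipschitz, takes values in $[0,1]$, and vanishes for $x\ge\theta_{k-1}-\delta$.

For $z\ne0$, sort the coordinates as $z_{(1)}\ge\dots\ge z_{(n)}$, breaking ties by index. In this subsection $N$ stands for $N(z)$. Put $R_k=\sum_{j\ge k}z_{(j)}$ and $\theta_k=\log(1+R_k)/\log N$, so that $\theta\in\Theta_n$. Let $\omega(z)$ assign the value $\rho_k(\theta_1,\dots,\theta_k)$ to the coordinate in position $k$. Set $L(0)=0$ and
\[
L(z):=R_1-\sum_{k=2}^n\int_0^{R_k}\psi_k\Big(\theta_1,\dots,\theta_{k-1},\frac{\log(1+y)}{\log N}\Big)\,dy .
\]

\paragraph{Part (a)} The $k$th integrand lies in $[0,1]$ and vanishes unless
\begin{equation}\label{eq:supp}
1+y<(1+R_{k-1})N^{-\delta}.
\end{equation}
Each integral is therefore between $0$ and $\min\{R_1,N^{1-\delta}\}$, which gives (a).

\paragraph{Part (b)} Since $z_{(k)}\le R_k\le nz_{(k)}$, we have $|\theta_k\log N-\log(1+z_{(k)})|\le\log n$. Reorder $v$ in the same way as $z$. The hypothesis of (b) then gives $\ip{v}{\theta}\ge-\delta$, and Lemma~\ref{lem:round} applies.

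\paragraph{Part (c)} Let $D=z'-z$. The function $s\mapsto L(z_s)$ is continuous. Apart from finitely many points, $[0,1]$ splits into open intervals on which the order of the coordinates is constant. On such an interval, let $D_{(j)}$ be the entry of $D$ in position $j$, and let a dot denote the derivative in $s$. Then $\dot R_k=\sum_{j\ge k}D_{(j)}$, and for $j\le k-1$,
\[
|\dot\theta_j|\le\frac{|\dot R_j|}{(1+R_j)\log N}+\frac{\theta_j|\dot R_1|}{N\log N}\le\frac{2\|D\|_1}{1+R_{k-1}} .
\]
The last argument of $\psi_k$ obeys the same bound for each fixed $y\le R_k$. So the $k$th integrand changes at a rate of at most $C\|D\|_1/(1+R_{k-1})$. By \eqref{eq:supp}, it changes only on a set of length at most $(1+R_{k-1})N^{-\delta}$. Hence $L(z_s)$ is Lipschitz in $s$, and for almost every $s$,
\[
\frac{d}{ds}L(z_s)=\dot R_1-\sum_{k=2}^n(\rho_{k-1}-\rho_k)\dot R_k+\mathrm{err},\qquad|\mathrm{err}|\le C\|D\|_1N^{-\delta}.
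\]
Summation by parts turns the main terms into $\sum_j\rho_jD_{(j)}=\ip{\omega(z_s)}{D}$. Integrating over $s$ proves (c).\qed

\section{Auxiliary Lemma}\label{app:aux}
\begin{Lemma}\label{lem:foster}
Suppose that every state $x\notin\cK$ has an integer window $T(x)\ge1$ for which \eqref{eq:foster} holds. Then the system is stable and $\EE\|Q(\infty)\|_1\le CN_\eps^3/\eps$.
\end{Lemma}
\begin{proof}
Set $T(x)=1$ on $\cK$. By Lemma~\ref{lem:lyap}(a), the left side of \eqref{eq:foster} is then at most $\beta:=CN_\eps^3$ for $x\in\cK$. Define $t_0=0$ and $t_{j+1}=t_j+T(X(t_j))$. The process
\[
V(X(t_j))+\lambda\sum_{s<t_j}N(Q(s))-\beta\,\#\{k<j:X(t_k)\in\cK\}
\]
is a supermartingale in $j$. Stopping it at the first $j$ with $X(t_j)\in\cK$ shows that the mean time to reach $\cK$ from $x$ is at most $V(x)/\lambda$. Stopping it at the first $j$ with $t_j\ge t$, which satisfies $j\le t$, gives
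\begin{equation}\label{eq:avg}
\lambda\sum_{s<t}\EE N(Q(s))\le V(X(0))+\beta t .
\end{equation}

From any state of $\cK$, the following events lead to $o$. First, all holders release and nobody probes. Next, for each link in turn, its owner receives a packet, probes the link alone and successfully, and releases it. All backoff counters are now zero. Finally, with no further arrivals, the nodes empty their queues by solitary successful probes and releases, and S3 clears the other variables. The number of slots needed is bounded on $\cK$. The probability of the sequence is bounded away from zero, because queues and counters stay bounded and $a_0\le a_i\le1-\eps$.

After a bounded number of slots from $\cK$, the function $V$ is bounded, and hence so is the mean time to return to $\cK$. A geometric number of trials therefore reaches $o$ in finite mean time, which is stability. Divide \eqref{eq:avg} by $\lambda t$ and let $t\to\infty$. The ergodic theorem and Fatou's lemma give $\EE N(Q(\infty))\le\beta/\lambda$.
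\end{proof}

\end{document}
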